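\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[bookmarks=false]{hyperref}

\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem*{thmperiod}{Theorem~\ref{T:period}}
\newtheorem*{thmdrinfeld}{Theorem~\ref{T:drinfeld}}
\newtheorem*{thmdifference}{Theorem~\ref{T:difference}}
\newtheorem*{thmzeta}{Theorem~\ref{T:zeta}}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}
\numberwithin{equation}{subsection}

\newcommand{\FF}{\mathbb{F}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\GG}{\mathbb{G}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\MM}{\mathbb{M}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
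\newcommand{\cM}{\mathcal{M}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\bc}{\mathbf{c}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\bg}{\mathbf{g}}
\newcommand{\bh}{\mathbf{h}}
\newcommand{\bk}{\mathbf{k}}
\newcommand{\bm}{\mathbf{m}}
\newcommand{\bp}{\mathbf{p}}
\newcommand{\bl}{\boldsymbol{\lambda}}
\newcommand{\ut}{\underline{t}_s}
\newcommand{\oK}{\overline{K}}
\newcommand{\oF}{\overline{F}}
\newcommand{\tpi}{\widetilde{\pi}}
\newcommand{\tPsi}{\widetilde{\Psi}}
\newcommand{\tGamma}{\widetilde{\Gamma}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Mat}{Mat}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\spr}{sp}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\trdeg}{tr.deg}

\begin{document}

\title[Periods and logarithms over Tate algebras]{Algebraic independence of periods and logarithms \\ over Tate algebras}
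\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 11J93; Secondary 11G09, 11M38, 12H10}

\begin{abstract}
We prove the analogue of Grothendieck's period conjecture over Tate algebras in several variables, for Frobenius difference equations whose coefficients are algebraic functions. We deduce all algebraic relations among the periods, quasi-periods, and logarithms of a rigid analytically trivial Drinfeld module over a Tate algebra with algebraic coefficients. This settles the logarithmic case of a conjecture of Pellarin. For a large class of non-isotrivial modules we show that the Legendre relation also accounts for every algebraic difference equation among these quantities. Finally, we find all algebraic relations among Pellarin $L$-values.
\end{abstract}

\keywords{Drinfeld modules, Tate algebras, periods, algebraic independence, Pellarin $L$-values}

\maketitle

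\section{Introduction}

\subsection{Background}
Pellarin's $L$-values~\cite{Pel12} are elements of Tate algebras, and Angl\`es, Pellarin, and Tavares Ribeiro~\cite{APT16} explained their arithmetic through logarithms on Drinfeld modules over these algebras. Gezmi\c{s} and Papanikolas~\cite{GP19} then proved the de Rham isomorphism for such modules in any rank. This attaches to each of them an invertible period matrix, whose determinant is given by a Legendre relation. It is natural to ask which other relations its entries satisfy.

For ordinary Drinfeld modules the answer is known. Using the criterion of Anderson, Brownawell, and Papanikolas~\cite{ABP04}, Papanikolas~\cite{P08} showed that the transcendence degree of the periods of a $t$-motive is the dimension of its Galois group. From this, Chang and Papanikolas~\cite{CP12} found all relations among periods and logarithms of a Drinfeld module, and Chang and Yu~\cite{CY07} found all relations among Carlitz zeta values. See~\cite{MN26} for recent developments.

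Pellarin~\cite{Pel17} proposed a transcendence theory over Tate algebras and formulated conjectures for it. He stressed that a second question arises there: twisting is no longer an algebraic operation, so one should also determine the algebraic \emph{difference} relations. As far as we know, previous results in this setting concern particular functions or linear relations (e.g., see \cite{GPel}, \cite{Pel17}). In this paper we prove the general period theorem over Tate algebras and apply it to both questions.

\subsection{The period theorem}
Let $A=\FF_q[\theta]$ and $K=\FF_q(\theta)$, where $q$ is a power of a prime $p$, and let $\CC_\infty$ be a completed algebraic closure of $\FF_q((1/\theta))$. Let $\TT_s$ be the Tate algebra over $\CC_\infty$ in the variables $\ut=(t_1,\dots,t_s)$, and let $\KK$ be the completion of its fraction field for the Gauss norm. Raising coefficients to the $q$-th power defines an automorphism $\tau$ of $\KK$. We write $f^{(i)}=\tau^i(f)$, and we let $\tau$ fix a further variable~$z$. The role of the algebraic numbers is played by
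\[
  \cQ := \{ f\in\KK \mid f \text{ is algebraic over } K_s:=K(\ut)\}.
\]

Call $\Phi\in\Mat_r(\cQ[z])$ \emph{admissible} if $\det\Phi^{(i)}(\theta)\neq0$ for all $i\geqslant1$. This holds in particular if $\det\Phi=c(z-\theta)^d$ with $c\neq0$. A \emph{trivialization} of $\Phi$ is a matrix $\Psi$ over the Tate algebra $\KK\langle z\rangle$ with
\[
  \Psi^{(-1)}=\Phi\Psi,\qquad \det\Psi\neq0.
\]
Its entries are entire in $z$, and it has a difference Galois group $\Gamma_\Psi\subseteq\GL_r$ over $\FF_q(\ut,z)$ (see \S\ref{SS:entire} and \S\ref{SS:galois}).

\begin{thmperiod}
Let $\Psi$ be a trivialization of an admissible matrix.
\begin{enumerate}
\item[(a)] Every polynomial relation over $\cQ$ among the entries of $\Psi(\theta)$ is the specialization at $z=\theta$ of a polynomial relation over $\cQ[z]$ among the entries of $\Psi$.
\item[(b)] We have $\trdeg_{K_s}K_s(\Psi(\theta))=\dim\Gamma_\Psi$.
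\end{enumerate}
\end{thmperiod}

\begin{remark}
For $s=0$ this is the theorem of \cite{ABP04} and \cite{P08}, with the hypothesis on $\det\Phi$ used by Chang~\cite{Chang09}. Mahler's method is another route to results of this type (see \cite{Denis06}, \cite{Estienne}, \cite{Fernandes}). In all of these arguments the twists of $\Phi$ stay in a fixed global field. For $s\geqslant1$ they need not even stay in a finite extension of $K_s$: if $p$ is odd, the first $m$ twists of $\sqrt{1-t_1/\theta}$ generate an extension of degree $2^m$. We therefore give a different proof, which uses neither Siegel's lemma nor a criterion for algebraic independence. It opposes an estimate that is doubly exponential in $m$ to one that is simply exponential, so the growth of the field does no harm.
\end{remark}

\subsection{Periods and logarithms of Drinfeld modules} \label{SS:introdrinfeld}
Let $\phi$ be the Drinfeld $A[\ut]$-module over $\TT_s$ with $\phi_\theta=\theta+A_1\tau+\dots+A_r\tau^r$, and let $\Lambda_\phi\subseteq\TT_s$ be the kernel of its exponential. We assume
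\begin{equation} \label{E:hyp}
 A_1,\dots,A_r\in\TT_s\cap\cQ,\qquad A_r\in\TT_s^\times,\qquad \Lambda_\phi \text{ is free of rank $r$ over } A[\ut].
\end{equation}
These are the hypotheses of the de Rham isomorphism in \cite{GP19}, together with algebraicity of the coefficients. For $1\leqslant j\leqslant r-1$, let $F_{\delta^j}\in\tau\TT_s[[\tau]]$ be the quasi-periodic operator defined by $F_{\delta^j}\theta-\theta F_{\delta^j}=\tau^j\exp_\phi$. Like $\exp_\phi$, it converges on all of $\KK$. For $y\in\KK$ put
\[
  \Pi(y):=\bigl(-y,\ F_{\delta^1}(y),\ \dots,\ F_{\delta^{r-1}}(y)\bigr).
\]
If $\lambda_1,\dots,\lambda_r$ is a basis of $\Lambda_\phi$, then the matrix $\Pi$ with rows $\Pi(\lambda_i)$ represents the de Rham isomorphism. The \emph{field of multipliers}
\[
  K_\phi:=\{c\in\KK \mid cK_s\Lambda_\phi\subseteq K_s\Lambda_\phi\}
\]
is an extension of $K_s$ whose degree divides $r$.

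\begin{thmdrinfeld}
Let $\phi$ satisfy \eqref{E:hyp}. Let $y_1,\dots,y_n\in\KK$, $n\geqslant0$, be linearly independent over $K_\phi$ modulo $K_s\Lambda_\phi$, with $\exp_\phi(y_i)\in\cQ$ for all $i$. Then
\[
  \trdeg_{K_s}K_s\bigl(\Pi,\Pi(y_1),\dots,\Pi(y_n)\bigr)=\frac{r^2}{[K_\phi:K_s]}+rn.
\]
\end{thmdrinfeld}

\begin{remark}
(a) For $s=0$ this is due to Chang and Papanikolas~\cite{CP12}, who rely on Pink's open image theorem~\cite{Pink97}. That theorem is not available over Tate algebras, where torsion points can be transcendental. We use instead a statement about algebraic monoids (Proposition~\ref{P:corank}), which allows $K_\phi/K_s$ to be inseparable.

(b) Let $C$ be the Carlitz module. Pellarin~\cite[\S3.3]{Pel17} conjectured that if $y_1,\dots,y_n$ are linearly independent over $A[\ut]$, then the $y_i$ and $\exp_C(y_i)$ generate a field of transcendence degree at least $n$ over $K_s$. We obtain this whenever the $\exp_C(y_i)$ are algebraic (see \S\ref{SS:carlitz}). We do not prove the conjecture in general.
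\end{remark}

Elements of $\KK$ are \emph{transformally independent} over a subfield if all of their twists $f^{(j)}$, $j\geqslant0$, are algebraically independent over it. An element of $\CC_\infty$ satisfies $f^{(1)}=f^q$, so the next result has no counterpart for $s=0$. We write $\deg$ for the total degree in $\ut$.

\begin{thmdifference}
In the situation of Theorem~\ref{T:drinfeld}, suppose that \textup{(i)} $K_\phi=K_s$, \textup{(ii)} $A_1,\dots,A_r\in\oK(\ut)$, and \textup{(iii)} $r\deg A_i>i\deg A_r$ for some $i$. Then any $r^2-1$ entries of $\Pi$, together with the entries of $\Pi(y_1),\dots,\Pi(y_n)$, are transformally independent over the field generated over $\cQ$ by the twists of $\det\Pi$.
\end{thmdifference}

By the Legendre relation \cite[\S8.1]{GP19}, $\det\Pi$ is the Carlitz period $\tpi$ divided by an Anderson--Thakur element, so it does satisfy a difference equation. Conditions (ii) and (iii) hold for every non-constant module with coefficients in $\oK[\ut]$ and $A_r=1$. In \S\ref{SS:example} we check all the hypotheses for the modules $\theta+t_1\tau+\tau^r$ of \cite[\S8.3]{GP19}.

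\subsection{Pellarin $L$-values}
For $n\geqslant1$ and $\bm=(m_1,\dots,m_s)\in\ZZ_{\geqslant0}^s$, set $|\bm|=\sum m_i$ and
\[
  \zeta(n;\bm):=\sum_{a\in A \text{ monic}}\frac{a(t_1)^{m_1}\cdots a(t_s)^{m_s}}{a^n}\in\TT_s.
\]
Let $\omega$ be the Anderson--Thakur function and $\omega^\bm=\prod\omega(t_i)^{m_i}$. Two families of relations are known. First, $\zeta(pn;p\bm)=\zeta(n;\bm)^p$. Second, by Angl\`es and Pellarin~\cite{AP14}, $\zeta(n;\bm)\,\omega^\bm/\tpi^n\in K_s$ whenever $n\equiv|\bm|\pmod{q-1}$. There are no others.

\begin{thmzeta}
The elements $\tpi,\omega(t_1),\dots,\omega(t_s)$, together with all $\zeta(n;\bm)$ such that $n\not\equiv|\bm|\pmod{q-1}$ and $(n,\bm)\notin p\ZZ^{s+1}$, are algebraically independent over $K_s$.
\end{thmzeta}

Since $\zeta(n;\bm)^{(1)}=\zeta(qn;\bm)$, this determines the difference relations as well. The case $s=0$ is the theorem of Chang and Yu~\cite{CY07}.

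\subsection{Outline of the paper}
After preliminaries in \S\ref{S:notation}, we prove Theorem~\ref{T:period} in \S\ref{S:criterion}. Two results on algebraic groups are established in \S\ref{S:groups}. We prove Theorem~\ref{T:drinfeld} in \S\ref{S:drinfeld} and Theorem~\ref{T:difference} in \S\ref{S:difference}. Carlitz logarithms, Pellarin $L$-values, and a non-isotrivial example are treated in \S\ref{S:applications}.

\section{Notation and preliminaries} \label{S:notation}

\subsection{Table of notation}
In addition to $A$, $K$, $K_s$, $\KK$, and $\cQ$, we use these symbols.
\medskip

\begin{tabular}{p{0.7in}@{\hspace{5pt}$=$\hspace{5pt}}p{4in}}
$\oK$ & the algebraic closure of $K$ in $\CC_\infty$. \\
$\|\cdot\|$ & the Gauss norm on $\KK$ and $\KK\langle z\rangle$, with $\|\theta\|=q$. \\
$\sigma$ & $\tau^{-1}$. \\
$\bk$ & $\overline{\FF}_q(\ut)$, a subfield of $\KK$ mapping onto its residue field. \\
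$F$ & $\FF_q(\ut,z)$. \\
$\MM$ & the fraction field of the ring of entire series in $\KK[[z]]$.
\end{tabular}
\medskip

Note that $\|f^{(1)}\|=\|f\|^q$, that $\oK(\ut)$ is dense in $\KK$, and that $\tau$ is an automorphism of each of $\bk$, $\cQ$, and $\MM$. The derivations $\partial/\partial t_i$ extend by continuity to $\KK$, and from there to $\MM$.

\subsection{Laurent series}
If $u\in\oK$ and $0<\|u\|<1$, then the closure of $\bk(u)$ in $\KK$ is $\bk((u))$, and $\tau^m$ maps it onto $\bk((u^{q^m}))$. If $N$ is a power of $p$, each $f\in\bk((u))$ can be written uniquely as
\[
  f=\sum_{i=0}^{N-1}u^if_i,\qquad f_i\in\bk((u^N)).
\]
We call the $f_i$ the \emph{$N$-components} of $f$. Their good behavior for algebraic series is familiar from Christol's theorem~\cite{Christol}.

\begin{lemma} \label{L:laurent}
\textup{(a)} Every finite subset of $\cQ$ lies in some field $\bk((u))$.

\textup{(b)} If $f\in\cQ\cap\bk((u))$, then $f\in\bk(u)[f^N]$, and the $N$-components of $f$ lie in $\cQ$.
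\end{lemma}

\begin{proof}
(a) Choose $a$ so that $f^{p^a}$ is separable over $K_s$ for each $f$ in the set. By Krasner's lemma, $f^{p^a}\in\bk((1/\theta))(g)$ for any $g\in\oK(\ut)$ close enough to $f^{p^a}$. The coefficients of these finitely many $g$ generate a finite extension $K'$ of $K$. If $u\in K'$ is a uniformizer for $\|\cdot\|$, then all $f^{p^a}$ lie in $\bk((u))$. Now if $h\in\KK$ and $h^p=\sum c_ju^j\in\bk((u))$, then each $\partial/\partial t_i$ kills each $c_j$. Hence $c_j\in\bk^p$ and $h\in\bk((u^{1/p}))$. Applying this $a$ times proves (a).

(b) The elements $t_1,\dots,t_s,u$ form a $p$-basis of $\bk(u)$, and the corresponding derivations extend to $\bk((u))$. So $\bk((u))$ is separable over $\bk(u)$. Therefore $\bk(u)(f)=\bk(u)[f^N]=\sum_{i<N}u^i\,\bk(u^N)[f^N]$.
\end{proof}

\subsection{Entire functions} \label{SS:entire}
The next lemma is a quantitative form of \cite[Prop.~3.1.3]{ABP04}.

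\begin{lemma} \label{L:entire}
Let $\Phi\in\Mat_n(\cQ[z])$, and let $\psi=\sum\psi_jz^j$ be a column vector over $\KK\langle z\rangle$ with $\psi^{(-1)}=\Phi\psi$. There is a field $\bk((u))$ containing the coefficients of $\Phi$ and $\psi$, as well as any prescribed finite subset of $\cQ$. Moreover, there is $\gamma>1$ with $\ord_u(\psi_j)\geqslant\gamma^j$ for all large $j$. In particular $\psi$ is entire.
\end{lemma}

\begin{proof}
Let $c=\max(1,\|\Phi^{(1)}\|)$, and choose a vector $\psi^*$ over $\oK(\ut)[z]$ such that $\eta=\psi-\psi^*$ has $c\|\eta\|<1$. Then $\eta=b+\Phi^{(1)}\eta^{(1)}$, where $b=\Phi^{(1)}\psi^{*(1)}-\psi^*$ is polynomial in $z$ and $\|b\|\leqslant\|\eta\|$. Iterating, we find
\[
  \psi=\psi^*+\sum_{i\geqslant0}\Phi^{(1)}\cdots\Phi^{(i)}b^{(i)}.
\]
The $i$-th term has degree $O(i+1)$ in $z$ and norm at most $(c\|\eta\|)^{q^i}$. This gives the estimate, and Lemma~\ref{L:laurent}(a) applied to the coefficients of $\Phi$ and $\psi^*$ gives the field.
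\end{proof}

\begin{lemma} \label{L:regular}
The fixed field of $\tau$ in $\MM$ is $F$. The field $\MM$ is separable over $\cQ(z)$, and $\cQ(z)$ is algebraically closed in $\MM$.
\end{lemma}

\begin{proof}
A nonzero fixed element $f$ has Gauss norm $1$, and its residue in $\overline{\FF}_q(\ut,z)$ is fixed, so equals some $f_0\in F$. Then $f-f_0$ is fixed and has norm less than $1$, so it vanishes.

As $\cQ(z)$ is algebraic over $\oK(\ut,z)$, we have $[\cQ(z):\cQ(z)^p]\leqslant p^{s+1}$. The partial derivatives show that $t_1,\dots,t_s,z$ are $p$-independent in $\MM$. They therefore form a $p$-basis of $\cQ(z)$ that stays $p$-independent in $\MM$, and this is MacLane's criterion for separability.

Let $f\in\MM$ be algebraic over $\cQ(z)$. After multiplying by a polynomial we may assume that it is integral over $\cQ[z]$. The ring of analytic functions on a closed disc is integrally closed, so $f$ is entire. It has polynomial growth, so $f\in\KK[z]$. Its values on $\cQ$ are elements of $\KK$ algebraic over $\cQ$, hence lie in $\cQ$. By interpolation, $f\in\cQ[z]$.
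\end{proof}

\subsection{Difference Galois groups} \label{SS:galois}
Let $\Psi$ be a trivialization of an admissible $r\times r$ matrix. Put $Z_\Psi=\Spec\cQ(z)[\Psi,1/\det\Psi]$, and let $\Gamma_\Psi$ be the smallest closed $F$-subscheme of $\GL_r$ containing the point
\[
  (\Psi\otimes1)^{-1}(1\otimes\Psi)\in\GL_r(\MM\otimes_{\cQ(z)}\MM).
\]
By Lemma~\ref{L:regular}, the triple $(F,\cQ(z),\MM)$ is $\sigma$-admissible in the sense of \cite[\S4.1]{P08}, so the following applies.

\begin{theorem}[{Papanikolas \cite[Thms.~4.2.11, 4.3.1]{P08}}] \label{T:torsor}
The scheme $\Gamma_\Psi$ is a closed subgroup scheme of $\GL_r$ over $F$, and right multiplication makes $Z_\Psi$ a $\Gamma_\Psi$-torsor over $\cQ(z)$. The group $\Gamma_\Psi$ is smooth and connected, of dimension $\trdeg_{\cQ(z)}\cQ(z)(\Psi)$.
\end{theorem}

The second sentence follows from the first, since $Z_\Psi$ is geometrically integral by Lemma~\ref{L:regular}. We use two consequences repeatedly.
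\begin{itemize}
\item A $\Gamma_\Psi$-invariant morphism from $Z_\Psi$ to a variety over $\cQ(z)$ is constant. Thus its value at $\Psi$ is a $\cQ(z)$-rational point.
\item Suppose that $\Psi\in\cG(\MM)$ for a closed subgroup $\cG\subseteq\GL_r$, and that $\varrho$ is a representation of $\cG$, both defined over $\FF_q$. Then the definition gives $\Gamma_\Psi\subseteq\cG$ and $\Gamma_{\varrho(\Psi)}=\varrho(\Gamma_\Psi)$. We apply this to diagonal blocks and their determinants.
\end{itemize}

\section{The period theorem} \label{S:criterion}

\subsection{Moderate elements} \label{SS:moderate}
Fix $L=\bk((u))$ and a finite set $S\subseteq L\cap\cQ$ containing $u$. Write $S^N=\{x^N\mid x\in S\}$. By Lemma~\ref{L:laurent}(b) there is a nonzero $b\in\bk[u]$ with $bS\subseteq\bk[u,S^q]$. We adjoin $1/b=b^{q-1}(1/b)^q$ to $S$, after which
\begin{equation} \label{E:closed}
  S\subseteq\bk[u,S^q].
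\end{equation}
Put $S_m=S\cup S^{(1)}\cup\dots\cup S^{(m)}$. Throughout this section $m\to\infty$, and implied constants do not depend on $m$.

\begin{definition}
A family of elements of $L$, depending on $m$, is \emph{moderate} if its members are polynomials over $\bk$ of degree $e^{O(m)}$ in the elements of $S_{m+O(1)}$, with the same implied constants for all members. A matrix over $L[z]$ is moderate if its coefficients form a moderate family.
\end{definition}

Arbitrary sums, products of $e^{O(m)}$ factors, and a bounded number of twists preserve moderateness. Hence the minors of a moderate matrix of size $e^{O(m)}$ are moderate.

\begin{lemma} \label{L:moderate}
\textup{(a)} The $q^m$-components of a moderate family are moderate.

\textup{(b)} The nonzero members $f$ of a moderate family satisfy $|\ord_u(f)|\leqslant e^{O(m)}$.
\end{lemma}

\begin{proof}
Let $N=q^m$ and $M=m+O(1)$.

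(a) By \eqref{E:closed}, each element of $S$ is a polynomial of degree at most some constant $c$ in $u$ and $S^q$. Raising to the power $q^l$, each element of $S^{q^l}$ is a polynomial of degree at most $c$ in $u^{q^l}$ and $S^{q^{l+1}}$. After $m$ substitutions, each element of $S$ is a polynomial of degree $e^{O(m)}$ in $u$ and $S^N$. Applying $\tau^i$ for $i\leqslant M$, we see that every element of $S_M$, and so every member of the family, is a polynomial of degree $e^{O(m)}$ in $u$ and $S_M^N$. Since $u^N\in S_M^N\subseteq\bk((u^N))$, the components are obtained by sorting the exponents of $u$ modulo $N$.

(b) Let $d=[\bk(S):\bk(u)]$. Then $[\bk(S^{(i)}):\bk(u^{q^i})]=d$, so the function field $\bk(S_M)$ has degree at most $d^{M+1}$ over $\bk(u)$. It therefore has degree at most $q^Md^{M+1}$ over $\bk(S^{(i)})$ for each $i\leqslant M$. For $x\in S$, the degree of the polar divisor of $x^{(i)}$ in $\bk(S^{(i)})$ does not depend on $i$. So in $\bk(S_M)$ the polar divisors of the elements of $S_M$, and hence that of $f$, have degree at most $e^{O(m)}$. The divisor of zeros of $f$ has the same degree, and $\ord_u$ is one of the normalized valuations of $\bk(S_M)/\bk$.
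\end{proof}

\subsection{A linear independence criterion}

\begin{proposition} \label{P:independent}
Let $\Phi\in\Mat_n(\cQ[z])$ be admissible, and let $\psi$ be a column vector over $\KK\langle z\rangle$ with $\psi^{(-1)}=\Phi\psi$. If the entries of $\psi$ are linearly independent over $\cQ(z)$, then those of $\psi(\theta)$ are linearly independent over $\cQ$.
\end{proposition}

\begin{proof}
Suppose that $\rho\,\psi(\theta)=0$ for a nonzero row vector $\rho$ over $\cQ$. Since $\psi=\Phi^{(1)}\cdots\Phi^{(m)}\psi^{(m)}$ and $\Phi$ is admissible,
\begin{equation} \label{E:rhom}
  \rho_m\psi^{(m)}(\theta)=0,\qquad\text{where}\quad \rho_m:=\rho\cdot(\Phi^{(1)}\cdots\Phi^{(m)})(\theta)\neq0.
\end{equation}
Choose $L=\bk((u))$ and $\gamma$ as in Lemma~\ref{L:entire}, with $\theta$ and the entries of $\rho$ in $L$.

\emph{Step 1: we may assume that $\theta\notin\bk((u^p))$.}
Let $a$ be maximal such that $\theta\in L':=\bk((u^{p^a}))$. The coefficients of $\Phi^{(a)}$ and $\psi^{(a)}$ lie in $L'$, and so do the entries of $\psi^{(a)}(\theta)$. Hence every $p^a$-component of $\rho_a$ annihilates $\psi^{(a)}(\theta)$. These components are defined over $\cQ$ by Lemma~\ref{L:laurent}(b), and one of them, say $\rho'$, is nonzero. We replace $(\Phi,\psi,\rho,u)$ by $(\Phi^{(a)},\psi^{(a)},\rho',u^{p^a})$. All hypotheses and the estimate of Lemma~\ref{L:entire} are preserved.

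Now let $N=q^m$ and $L_m=\bk((u^N))$. Then $\theta^N\in L_m$ but $\theta^{N/p}\notin L_m$, so $1,\theta,\dots,\theta^{N-1}$ are linearly independent over $L_m$. Take $S$ in \S\ref{SS:moderate} to contain $\theta$, the entries of $\rho$, and the coefficients of $\Phi$. Then $\rho_m$ is moderate.

\emph{Step 2: the auxiliary function.}
Let $D=\lfloor(1-1/n)N\rfloor$. We look for a row vector $P=(P_1,\dots,P_n)$ over $L_m[z]$, of degree at most $D$, such that $P(\theta)$ is a multiple of $\rho_m$. If $\rho_{m,k}\neq0$, this means
\[
  \rho_{m,k}P_i(\theta)=\rho_{m,i}P_k(\theta)\qquad(i\neq k).
\]
Taking $N$-components gives $(n-1)N$ homogeneous linear equations over $L_m$ in $n(D+1)>(n-1)N$ unknowns. Their coefficients are moderate by Lemma~\ref{L:moderate}(a). Cramer's rule provides a moderate solution $P\neq0$. Set
\[
  \Xi:=P\psi^{(m)}=\sum_{j\geqslant0}\xi_jz^j\in L_m[[z]].
\]
This series is entire, and $\Xi(\theta)=0$ by \eqref{E:rhom}. It is nonzero, because $P$ has coefficients in $\cQ$ and the entries of $\psi^{(m)}$ are linearly independent over $\cQ(z)$. We extend $\ord_u$ to entire series as the minimum over the coefficients, and we estimate $\ord_u(\Xi)$ in two ways.

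\emph{Step 3: the lower bound.}
For $j\geqslant N$ we have $j-D\geqslant j/n$, so $\xi_j$ involves only the coefficients $\psi_i^{(m)}$ with $i\geqslant j/n$. For large $m$, Lemmas~\ref{L:entire} and~\ref{L:moderate}(b) give
\[
  \ord_u(\xi_j)\geqslant\gamma^{j/n}-e^{O(m)}\qquad(j\geqslant N).
\]
On the other hand, $0=\Xi(\theta)=\sum_{h<N}\theta^h\sum_{l\geqslant0}\xi_{h+lN}\theta^{lN}$, and the inner sums lie in $L_m$. By Step~1 they all vanish. Thus $\xi_h=-\sum_{l\geqslant1}\xi_{h+lN}\theta^{lN}$ for $h<N$. As $\gamma^{j/n}+j\ord_u(\theta)$ is increasing for large $j$, we conclude that
\begin{equation} \label{E:lower}
  \ord_u(\Xi)\geqslant\gamma^{q^m/n}-e^{O(m)}.
\end{equation}

\emph{Step 4: the upper bound.}
For $0\leqslant i\leqslant n$ we have
\[
  \Xi^{(i)}=\bigl(P^{(i)}\Phi^{(m+i+1)}\cdots\Phi^{(m+n)}\bigr)\psi^{(m+n)}.
\]
The $n+1$ row vectors in parentheses are moderate and have length $n$. By Cramer's rule there are moderate $b_0,\dots,b_n\in L[z]$, not all zero, with $\sum b_i\Xi^{(i)}=0$. Two of the nonzero terms in this sum must have the same valuation. So for some $i<j$,
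\[
  (q^j-q^i)\ord_u(\Xi)=\ord_u(b_i)-\ord_u(b_j)\leqslant e^{O(m)},
\]
by Lemma~\ref{L:moderate}(b). For large $m$ this contradicts \eqref{E:lower}.
\end{proof}

\begin{theorem}[{cf.~\cite[Thm.~3.1.1]{ABP04}}] \label{T:abp}
Let $\Phi\in\Mat_n(\cQ[z])$ be admissible, and let $\psi$ be a column vector over $\KK\langle z\rangle$ with $\psi^{(-1)}=\Phi\psi$. For every row vector $\rho$ over $\cQ$ with $\rho\,\psi(\theta)=0$, there is a row vector $P$ over $\cQ[z]$ with $P\psi=0$ and $P(\theta)=\rho$.
\end{theorem}

\begin{proof}
The row vectors over $\cQ[z]$ that annihilate $\psi$ form a direct summand. Choose $U\in\GL_n(\cQ[z])$ whose first rows are a basis of it. Then $U\psi=\binom{0}{\psi'}$, where the entries of $\psi'$ are linearly independent over $\cQ(z)$. This independence forces the upper right block of $U^{(-1)}\Phi U^{-1}$ to vanish. The lower right block $\Phi'$ satisfies $\psi'^{(-1)}=\Phi'\psi'$, and it is admissible because $\det\Phi'$ divides $\det\Phi$. By Proposition~\ref{P:independent}, $\rho\,U(\theta)^{-1}$ has the form $(\rho',0)$. We take $P=(\rho',0)U$.
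\end{proof}

\subsection{Algebraic relations}

\begin{theorem} \label{T:period}
Let $\Psi$ be a trivialization of an admissible matrix.
\begin{enumerate}
\item[(a)] Every polynomial relation over $\cQ$ among the entries of $\Psi(\theta)$ is the specialization at $z=\theta$ of a polynomial relation over $\cQ[z]$ among the entries of $\Psi$.
\item[(b)] We have $\trdeg_{K_s}K_s(\Psi(\theta))=\dim\Gamma_\Psi$.
\end{enumerate}
\end{theorem}

\begin{proof}
The passage from linear to algebraic relations follows \cite[\S5]{P08}. Let $\psi$ be the column formed by stacking $1$ and the columns of $\Psi$. Its Kronecker power $\psi^{\otimes d}$ satisfies the hypotheses of Theorem~\ref{T:abp} for the admissible matrix $(1\oplus\Phi^{\oplus r})^{\otimes d}$, and its entries are the monomials of degree at most $d$ in the entries of $\Psi$. This proves (a). The relations over $\cQ[z]$ form a direct summand, so their rank is unchanged by specialization. Hence these monomials span a $\cQ(z)$-space of the same dimension as the $\cQ$-space spanned by their values at $\theta$. Comparing growth as $d\to\infty$ gives $\trdeg_\cQ\cQ(\Psi(\theta))=\trdeg_{\cQ(z)}\cQ(z)(\Psi)$. Now (b) follows from Theorem~\ref{T:torsor}, since $\cQ$ is algebraic over $K_s$.
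\end{proof}

\section{Two results on algebraic groups} \label{S:groups}

\subsection{Degenerations of corank one}
The first lemma is a variant of the cocharacter criterion used by Pink in the appendix of \cite{Pink97}.

\begin{lemma} \label{L:absolute}
Over an algebraically closed field $k$, let $G\subseteq\GL(W)$ be a smooth connected closed subgroup acting irreducibly. If the closure of $G$ in $\End(W)$ contains an element of corank one, then $G=\GL(W)$.
\end{lemma}

\begin{proof}
The group $G$ is reductive, and the given element is the value at $\pi=0$ of some point of $G(k((\pi)))$ with entries in $k[[\pi]]$. By the Cartan decomposition~\cite{IM65}, this point equals $g_1\mu(\pi)g_2$ with $g_1,g_2\in G(k[[\pi]])$ and $\mu$ a cocharacter of $G$. Counted with multiplicity, exactly one weight of $\mu$ on $W$ is nonzero. So $G$ contains the torus $\{1+(a-1)\varepsilon \mid a\in k^\times\}$ for an idempotent $\varepsilon=w\otimes f$ of rank one.

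The Lie algebra $\mathfrak g$ contains $\varepsilon$ and is the sum of its weight spaces for this torus. For $g\in G$ it therefore contains
\[
  (1-\varepsilon)\,g\varepsilon g^{-1}\,\varepsilon=f(g^{-1}w)\cdot(1-\varepsilon)gw\otimes f.
\]
The condition $f(g^{-1}w)\neq0$ defines a dense open subset of $G$, and by irreducibility the corresponding vectors $gw$ span $W$. In a basis where $\varepsilon$ is the matrix unit $E_{11}$, we obtain $E_{i1}\in\mathfrak g$ for all $i$. Dually $E_{1j}\in\mathfrak g$ for all $j$. These elements generate $\mathfrak{gl}(W)$.
\end{proof}

\begin{proposition} \label{P:corank}
Let $\Gamma\subseteq\GL(V)$ be a smooth connected closed subgroup over a field $F$. Suppose that $V$ is a simple $\Gamma$-module and that $E=\End_\Gamma(V)$ is commutative. If the closure $\cM$ of $\Gamma$ in $\End(V)$ has a point of corank one over some extension of $F$, then $\Gamma$ is the full centralizer of $E$ in $\GL(V)$.
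\end{proposition}

\begin{proof}
By the density theorem, the linear span of $\Gamma$ is $\cB:=\End_E(V)$. We extend scalars to $\oF$, keeping the same notation. Then $V$ is free over the Artinian ring $E$. Let $\mathfrak m_1,\dots,\mathfrak m_l$ be its maximal ideals, let $W_i=V/\mathfrak m_iV$, and let $\det_i\colon\cB\to\oF$ be the determinant on $W_i$. The map $\cB\to\End(W_i)$ is onto, so $\det_i$ is an irreducible polynomial and $\Gamma$ acts irreducibly on $W_i$.

Having corank one is a locally closed condition, so the monoid $\cM(\oF)$ contains an element of corank one. Its cokernel is one of the modules $E/\mathfrak m_i$. Automorphisms of $\oF/F$ permute the $\mathfrak m_i$ transitively. So for each $i$ there is $x_i\in\cM(\oF)$ with cokernel $E/\mathfrak m_i$. It has corank one on $W_i$ and is invertible on the other $W_j$. By Lemma~\ref{L:absolute}, $\Gamma$ maps onto $\GL(W_i)$. This has two consequences.

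First,
\begin{equation} \label{E:boundary}
  \{y\in\cB\mid\det\nolimits_i(y)=0\}=\Gamma x_i\cB.
\end{equation}
Indeed, for such $y$ the module $yV$ lies in the inverse image of a hyperplane of $W_i$. That inverse image is $gx_iV$ for some $g\in\Gamma$, and as $V$ is free, $y\in gx_i\cB$.

Second, $0$ is a product of elements of $\Gamma$ and of the $x_i$. Indeed, for each $i$ some such product kills $W_i$. Multiplying these gives an element that kills every $W_i$, and such an element is nilpotent.

Suppose now that $\Gamma\neq\cB^\times$. Then $\Gamma\backslash\cB^\times$ has positive dimension, so the affine space $\cB$ carries a nonconstant rational function invariant under left multiplication by $\Gamma$. This function is not a constant times $\prod\det_i^{a_i}$. Otherwise the identity $\prod_{a_i>0}\det_i^{a_i}=\prod_{a_i<0}\det_i^{-a_i}$ would hold on $\cM$, whereas it fails at $x_i$ when $a_i\neq0$. So the numerator or the denominator has an irreducible factor $f$ that is not proportional to any $\det_i$.

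Since $\Gamma$ is connected, $f(gb)=\nu(g)f(b)$ for some character $\nu$ of $\Gamma$. Fix $b_0$ with $f(b_0)\neq0$ and put $\nu(x)=f(xb_0)/f(b_0)$. Then by continuity
\[
  f(xb)=\nu(x)f(b)\qquad(x\in\cM,\ b\in\cB).
\]
As $f$ does not vanish identically on \eqref{E:boundary}, we have $\nu(x_i)\neq0$ for all $i$. The second consequence now gives $\nu(0)\neq0$. But then $f(0)=\nu(0)f(b)$ shows that $f$ is constant, a contradiction.
\end{proof}

\subsection{Extensions}
For an $r\times r$ matrix $g$ and an $n\times r$ matrix $v$, write
\[
  [g,v]:=\begin{pmatrix}g&0\\v&I_n\end{pmatrix},\qquad\text{so that}\qquad[g,v][g',v']=[gg',vg'+v'].
\]
The following lemma plays the part of the smoothness arguments for unipotent radicals in \cite{CP12}, \cite{CY07}, and \cite{P08}.

\begin{lemma} \label{L:extension}
Let $\Psi$ and $\tPsi=[\Psi,G]$ be trivializations of admissible matrices. Suppose that $\Gamma_\Psi$ has a central cocharacter $\mu$ over $F$ whose weights on $F^r$ are all positive. Then there are $C\in\Mat_{n\times r}(F)$ and a smooth closed $F$-subgroup $U\subseteq\Mat_{n\times r}$, stable under right multiplication by $\Gamma_\Psi$, such that
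\[
  \Gamma_{[\Psi,G+C]}=\{[g,v]\mid g\in\Gamma_\Psi,\ v\in U\}.
\]
In particular $\dim\Gamma_{\tPsi}=\dim\Gamma_\Psi+\dim U$.
\end{lemma}

\begin{proof}
The group $\tGamma=\Gamma_{\tPsi}$ maps onto $\Gamma_\Psi$, with kernel a subgroup scheme $U$ of $\Mat_{n\times r}$. A maximal torus of $\tGamma$ defined over $F$ meets $U$ trivially, so it maps isomorphically onto a maximal torus of $\Gamma_\Psi$. The latter contains the image of $\mu$. Hence $\mu$ lifts to a cocharacter $a\mapsto[\mu(a),c(a)]$ of $\tGamma$ over $F$.

Replacing $G$ by $G+C$ conjugates $\tGamma$ by $[I_r,C]$. As representations of $\GG_m$ are semisimple, we can arrange in this way that $c=0$. Let $[g,v]$ be a point of $\tGamma$ with values in any $F$-algebra. Its conjugate $[g,v\mu(a)]$ lies in $\tGamma$ and is polynomial in $a$. Setting $a=0$ shows that $[g,0]$ lies in $\tGamma$. Thus $\tGamma\cong\Gamma_\Psi\times U$ as a scheme, and $U$ is smooth because $\tGamma$ is.
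\end{proof}

\section{Periods and logarithms of Drinfeld modules} \label{S:drinfeld}

\subsection{Anderson generating functions} \label{SS:agf}
Let $\phi$ satisfy \eqref{E:hyp}, and write $\exp_\phi=\sum\alpha_i\tau^i$. We recall the constructions of \cite[\S\S3.4, 4.4, 6.1]{GP19}. Put
\[
\Phi=\begin{pmatrix}
0&1&\cdots&0\\
\vdots&\vdots&\ddots&\vdots\\
0&0&\cdots&1\\
(z-\theta)/A_r^{(-r)}&-A_1^{(-1)}/A_r^{(-r)}&\cdots&-A_{r-1}^{(1-r)}/A_r^{(-r)}
\end{pmatrix}.
\]
This matrix is admissible, and the kernel of $\Phi(\theta)$ is spanned by the first standard column vector $\be_1$. Let $z$ act on $\cQ[\sigma]$ by right multiplication by $\phi_\theta^*=\theta+\sum A_i^{(-i)}\sigma^i$. Then $\cQ[\sigma]$ is a free $\cQ[z]$-module with basis $1,\sigma,\dots,\sigma^{r-1}$. On coordinate row vectors, left multiplication by $\sigma$ is $\bp\mapsto\bp^{(-1)}\Phi$.

For $y\in\KK$, the Anderson generating function $f_y=\sum_i\alpha_iy^{(i)}/(\theta^{q^i}-z)$ satisfies
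\[
  \phi_\theta(f_y)=zf_y+\exp_\phi(y),\qquad f_y^{(j)}(\theta)=F_{\delta^j}(y)\quad(1\leqslant j\leqslant r-1).
\]
Both identities follow by comparing the coefficients of the $y^{(i)}$. Let $\bg_y$ be the row vector whose $j$-th entry is $-\sum_{i=1}^{r-j+1}A_{i+j-1}^{(1-j)}f_y^{(i)}$, and let $\bh_y=(\exp_\phi(y),0,\dots,0)$. The entries of $\bg_y$ converge for $\|z\|\leqslant q$, and the first one is $-(z-\theta)f_y-\exp_\phi(y)$. Direct substitution gives
\begin{equation} \label{E:g}
  \bg_y^{(-1)}\Phi=\bg_y+\bh_y,\qquad(\bg_y+\bh_y)(\theta)\,\be_1=y.
\end{equation}
Moreover, $(\bg_y+\bh_y)(\theta)$ is the product of $\Pi(y)$ with a fixed matrix in $\GL_r(\cQ)$.

Let $\Theta$ be the matrix with rows $\bg_{\lambda_1},\dots,\bg_{\lambda_r}$. The main step in the proof of the de Rham isomorphism \cite[\S6.2]{GP19} is that $\Theta$ is invertible over the ring of power series over $\TT_s$ that converge for $\|z\|\leqslant q$. Hence $\Psi:=\Theta^{-1}$ is a trivialization of $\Phi$, the matrix $\Psi(\theta)$ is invertible, and
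\[
  \Theta(\theta)\in\Pi\cdot\GL_r(\cQ),\qquad\Theta(\theta)\,\be_1=\bl:=(\lambda_1,\dots,\lambda_r)^{\mathrm{tr}}.
\]
For $N\geqslant1$ we have
\begin{equation} \label{E:local}
  \Psi=\bigl(\Phi^{(1)}\cdots\Phi^{(N-1)}\bigr)\cdot\Phi^{(N)}\cdot\Psi^{(N)}.
\end{equation}
At $z=\theta^{q^N}$ the outer factors are invertible, while $\Phi^{(N)}$ has corank one and its determinant has a simple zero.

\subsection{The Galois group}
Let $E\subseteq\Mat_r(F)$ be the commutant of $\Gamma_\Psi$.

\begin{lemma} \label{L:simple}
The $\Gamma_\Psi$-module $F^r$ is simple.
\end{lemma}

\begin{proof}
Let $V'\subsetneq F^r$ be a stable subspace. The map $X\mapsto XV'$ from $Z_\Psi$ to a Grassmannian is invariant, so the span of $\Psi V'$ is defined over $\cQ(z)$. The row vectors $\bp$ over $\cQ[z]$ with $\bp\Psi V'=0$ therefore form a module of rank $r-\dim V'>0$. This module is stable under $\bp\mapsto\bp^{(-1)}\Phi$, so it is a nonzero left ideal of $\cQ[\sigma]$. Such an ideal has finite codimension over $\cQ$, hence rank $r$ over $\cQ[z]$. Thus $V'=0$.
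\end{proof}

\begin{lemma} \label{L:endo}
For $b\in E$, the matrix $B=\Psi b\Psi^{-1}$ has entries in $\cQ(z)$, satisfies $B^{(-1)}\Phi=\Phi B$, and is regular at $\theta^{q^j}$ for all $j\geqslant0$. There is a ring embedding $\partial\colon E\to K_\phi$, restricting to $z\mapsto\theta$ on $F$, such that
\[
  B(\theta)\,\be_1=\partial(b)\,\be_1,\qquad b(\theta)\,\bl=\partial(b)\,\bl.
\]
\end{lemma}

\begin{proof}
The map $X\mapsto XbX^{-1}$ on $Z_\Psi$ is invariant, so $B$ is rational. The identity follows from $b^{(-1)}=b$. Elements of $F$ are regular at $\theta$, and so $B$ is too. If $j\geqslant1$ and $B$ is regular at $\theta^{q^{j+1}}$, then $B^{(-1)}$ is regular at $\theta^{q^j}$, and so is $B=\Phi^{-1}B^{(-1)}\Phi$. As $B$ has finitely many poles, descending induction gives regularity at all $\theta^{q^j}$.

In particular $B^{(-1)}$ is regular at $\theta$, whence $\Phi(\theta)B(\theta)\be_1=0$. So $B(\theta)\be_1=\partial(b)\be_1$ for some $\partial(b)\in\cQ$, and $\partial$ is a ring homomorphism. It is injective because $E$ is a division ring by Lemma~\ref{L:simple}. Finally, $b\Theta=\Theta B$ gives $b(\theta)\bl=\partial(b)\bl$, so $\partial(b)\in K_\phi$.
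\end{proof}

\begin{proposition} \label{P:group}
The group $\Gamma_\Psi$ is the centralizer of $E$ in $\GL_r$, and $\partial(E)=K_\phi$. In particular $\dim\Gamma_\Psi=r^2/[K_\phi:K_s]$.
\end{proposition}

\begin{proof}
By Lemma~\ref{L:endo}, $E$ is a field. Let $e=[E:F]$. Choose a point $X$ of $Z_\Psi$ over the algebraic closure of $\cQ(z)$ inside an algebraic closure $\overline{\MM}$ of $\MM$. Then $X^{-1}\Psi\in\Gamma_\Psi(\overline{\MM})$. The entries of $X^{\pm1}$ are integral over $\cQ[z,1/d]$ for some nonzero $d\in\cQ[z]$. Take $N\geqslant1$ with $d(\theta^{q^N})\neq0$, and extend the valuation $\ord_{z=\theta^{q^N}}$ to $\overline{\MM}$. It is trivial on $F$. By \eqref{E:local}, $X^{-1}\Psi$ is integral and its reduction has corank one. This reduction lies in the closure of $\Gamma_\Psi$. So Proposition~\ref{P:corank} gives the first assertion, and $\dim\Gamma_\Psi=r^2/e$.

After reordering, $\lambda_1,\dots,\lambda_{r/e}$ is a $\partial(E)$-basis of $K_s\Lambda_\phi$. The relations $b(\theta)\Theta(\theta)=\Theta(\theta)B(\theta)$ show that $\cQ(\Pi)$ is generated by the $r^2/e$ entries in the first $r/e$ rows of $\Theta(\theta)$. By Theorem~\ref{T:period}, these entries are algebraically independent over $\cQ$. In particular $\lambda_1,\dots,\lambda_{r/e}$ are linearly independent over $K_\phi\subseteq\cQ$. This forces $[K_\phi:K_s]\leqslant e$, so $K_\phi=\partial(E)$.
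\end{proof}

\subsection{Algebraic independence} \label{SS:independence}

\begin{theorem} \label{T:drinfeld}
Let $\phi$ satisfy \eqref{E:hyp}. Let $y_1,\dots,y_n\in\KK$, $n\geqslant0$, be linearly independent over $K_\phi$ modulo $K_s\Lambda_\phi$, with $\exp_\phi(y_i)\in\cQ$ for all $i$. Then
\[
  \trdeg_{K_s}K_s\bigl(\Pi,\Pi(y_1),\dots,\Pi(y_n)\bigr)=\frac{r^2}{[K_\phi:K_s]}+rn.
\]
\end{theorem}

\begin{proof}
Let $\bg$ and $\bh$ be the matrices with rows $\bg_{y_i}$ and $\bh_{y_i}$. By \eqref{E:g}, $\tPsi:=[\Psi,\bg\Psi]$ is a trivialization of the admissible matrix $[\Phi,\bh]$, and
\[
  \cQ(\tPsi(\theta))=\cQ\bigl(\Pi,\Pi(y_1),\dots,\Pi(y_n)\bigr).
\]
The group $\Gamma_\Psi$ contains the scalars, so Lemma~\ref{L:extension} provides $C$ and $U$. By Theorem~\ref{T:period} and Proposition~\ref{P:group}, it suffices to prove that $U=\Mat_{n\times r}$.

Being smooth and stable under scalars, $U$ is a linear subspace defined over $F$. It is thus a submodule of a sum of $n$ copies of the simple module $\Mat_{1\times r}$, whose commutant is $E$. If it is proper, there are $b_1,\dots,b_n\in E$, not all zero, such that the map $\ell(v)=\sum v_ib_i$ vanishes on $U$, where the $v_i$ are the rows of $v$. Then $[X,Y]\mapsto\ell(Y)X^{-1}$ is invariant under $\Gamma_{[\Psi,\bg\Psi+C]}$. Putting $B_i=\Psi b_i\Psi^{-1}$ and $\bc=\ell(C)$, we obtain
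\[
  \bp:=\ell(\bg\Psi+C)\Psi^{-1}=\sum_i\bg_{y_i}B_i+\bc\,\Theta\in\Mat_{1\times r}(\cQ(z)).
\]
By \eqref{E:g} and Lemma~\ref{L:endo},
\begin{equation} \label{E:p}
  \bp^{(-1)}\Phi=\sum_i(\bg_{y_i}+\bh_{y_i})B_i+\bc\,\Theta=\bp+\sum_i\bh_{y_i}B_i.
\end{equation}
So if $\bp$ is regular at $\theta^{q^{j+1}}$, it is regular at $\theta^{q^j}$. By descending induction $\bp$ is regular at $\theta^q$, that is, $\bp^{(-1)}$ is regular at $\theta$. We evaluate the first equality of \eqref{E:p} at $\theta$ and multiply by $\be_1$. This yields
\[
  0=\sum_i\partial(b_i)\,y_i+\bc(\theta)\,\bl,
\]
contrary to the hypothesis on the $y_i$.
\end{proof}

\begin{corollary} \label{C:logs}
Let $\phi$ satisfy \eqref{E:hyp}. If $y_1,\dots,y_n\in\KK$ are linearly independent over $K_\phi$ and $\exp_\phi(y_i)\in\cQ$ for all $i$, then $y_1,\dots,y_n$ are algebraically independent over $K_s$.
\end{corollary}

\begin{proof}
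Choose a $K_\phi$-basis of $K_s\Lambda_\phi$ among the $\lambda_i$, and extend it by some of the $y_i$ to a basis of $K_s\Lambda_\phi+\sum K_\phi y_i$. By Theorem~\ref{T:drinfeld} and the end of the proof of Proposition~\ref{P:group}, this basis is algebraically independent over $\cQ$. The $y_i$ are linearly independent linear forms in it, with coefficients in $\cQ$.
\end{proof}

\section{Difference relations} \label{S:difference}

\subsection{The spread of a matrix}
We keep the notation of \S\ref{S:drinfeld}. Let $w$ be a real valuation on a field of characteristic $p$. For an invertible matrix $X$ over this field, let $w(X)$ be the least valuation of an entry, and set
\[
  \spr_w(X):=-w(X)-w(X^{-1})\geqslant0.
\]
This depends only on the class of $X$ in $\PGL_r$ and is subadditive on products. It is unchanged by inversion and by transposition. It is multiplied by $p$ under the map $\Fr$ that raises each entry to the $p$-th power.

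\begin{lemma} \label{L:spread}
Suppose that $A_1,\dots,A_r\in\oK(\ut)$ and that $r\deg A_i>i\deg A_r$ for some $i$. Let $w=-\deg$ on $\oK(\ut,z)$, where $\deg z=0$, and let $X_N=\Phi^{(1)}\cdots\Phi^{(N)}$. Then $\spr_w(X_N)\to\infty$ as $N\to\infty$.
\end{lemma}

\begin{proof}
Put $\kappa_0=-(\deg A_r)/r$ and $\kappa=\max_{1\leqslant i<r}(\deg A_i-\deg A_r)/(r-i)$. The hypothesis says that $\kappa>\kappa_0$. In the ring $\oK(\ut,z)[\sigma]$, divide to get
\[
  \sigma^N=Q_N\cdot(\phi_\theta^*-z)+R_N,\qquad\deg_\sigma R_N<r.
\]
The coefficients of $R_N$ form the first row of $X_N^{(-N)}$. Give $c\sigma^i$ the weight $\deg c+i\kappa$. Since $\deg$ is invariant under twisting, the associated graded ring is a twisted polynomial ring over a domain. The leading form of $\phi_\theta^*-z$ involves at least two powers of $\sigma$, so it does not divide $\sigma^N$. Hence $R_N$ has weight at least $N\kappa$, and $-w(X_N)\geqslant N\kappa-O(1)$. Also $\deg\det X_N=rN\kappa_0$, so $-w(X_N^{-1})\geqslant-N\kappa_0$. Adding these inequalities proves the lemma.
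\end{proof}

\subsection{Transformal independence}

\begin{theorem} \label{T:difference}
In the situation of Theorem~\ref{T:drinfeld}, suppose that \textup{(i)} $K_\phi=K_s$, \textup{(ii)} $A_1,\dots,A_r\in\oK(\ut)$, and \textup{(iii)} $r\deg A_i>i\deg A_r$ for some $i$. Then any $r^2-1$ entries of $\Pi$, together with the entries of $\Pi(y_1),\dots,\Pi(y_n)$, are transformally independent over the field generated over $\cQ$ by the twists of $\det\Pi$.
\end{theorem}

\begin{proof}
Condition (iii) implies $r\geqslant2$. For $f\in\MM$ and $j\geqslant0$ write $f_j(z)=f^{(j)}(z^{q^j})$, and use the same notation for matrices. The map $f\mapsto f_j$ is a field endomorphism commuting with $\tau$. It satisfies $f_j(\theta)=f(\theta)^{(j)}$, and it multiplies the order of vanishing at each point of $\CC_\infty$ by $q^j$.

With $\tPsi$ as in \S\ref{SS:independence}, each $\tPsi_j$ is therefore a trivialization of an admissible matrix. By Theorems~\ref{T:period} and~\ref{T:drinfeld} its group has dimension $r^2+rn$, so it is the group $\cG$ of all matrices $[g,v]$. Fix $J\geqslant1$, and let $\tGamma\subseteq\cG^J$ be the group of $\tPsi_0\oplus\dots\oplus\tPsi_{J-1}$. It maps onto each factor.

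\emph{Step 1: for $i\neq j$, the map $\tGamma\to\PGL_r\times\PGL_r$ given by the factors $i$ and $j$ is onto.}
Suppose not, and let $\Delta$ be the image. As $\PGL_r(\oF)$ is simple, Goursat's lemma shows that both projections $\Delta\to\PGL_r$ are bijective on $\oF$-points. An isogeny onto a group of type $A_{r-1}$ is a central isogeny composed with a power of Frobenius (see \cite[\S3]{BT73}), and two central isogenies from $\Delta$ onto an adjoint group differ by an automorphism. So, after possibly exchanging $i$ and $j$, the group $\Delta$ is the graph of $\alpha\circ\Fr^a$, with $a\geqslant0$ and $\alpha$ an automorphism of $\PGL_r$. Since $\Delta$ and the quotient map $\Fr^a$ are defined over $F$, so is $\alpha$. Thus $\alpha(g)=\beta g^*\beta^{-1}$, where $\beta\in\PGL_r(F)$ and $g\mapsto g^*$ is the identity or the inverse transpose. It follows by invariance that
\begin{equation} \label{E:goursat}
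  \Psi_j\,\beta=B\cdot\Fr^a(\Psi_i)^*\quad\text{in }\PGL_r(\MM),\qquad\text{with }B\in\PGL_r(\cQ(z)).
\end{equation}

We compare spreads for two valuations. First take $w=\ord_{z=\theta^{q^N}}$, with $N$ so large that $B$ and $\beta$ have spread $0$. By \eqref{E:local}, $\spr_w(\Psi)=1$, so \eqref{E:goursat} gives $q^j=p^aq^i$. In particular $a\neq0$.

Next let $w$ be any extension of $-\deg$ from $\oK(\ut,z)$ to $\cQ(z)$. Since $\Psi(\Psi^{(N)})^{-1}=X_N$ and $\beta$ is fixed by $\tau$, equation \eqref{E:goursat} gives
\[
  (X_N)_j=B\cdot\Fr^a\bigl((X_N)_i\bigr)^*\cdot(B^{(N)})^{-1}.
\]
Represent $B$ by a matrix. The entries of $B^{\pm1}$ satisfy monic equations over $\oK(\ut,z)$, and twisting does not change the degrees of the coefficients of these equations. So $\spr_w(B^{(N)})$ is bounded independently of $N$. The maps $f\mapsto f_i$ and $f\mapsto f_j$ also preserve $\deg$. Therefore $\spr_w(X_N)=p^a\spr_w(X_N)+O(1)$. As $a\neq0$, this contradicts Lemma~\ref{L:spread}.

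\emph{Step 2: $\tGamma$ contains $(\cG^1)^J$, where $\cG^1=\{[g,v]\mid\det g=1\}$.}
We argue with $\oF$-points. A subgroup of a finite product of perfect groups that maps onto every pair of factors is the whole product, as one sees by taking iterated commutators (this is Ribet's lemma). So by Step~1, $\tGamma$ maps onto $\PGL_r^J$, and its image in $\GL_r^J$ contains $\SL_r^J$.

Fix $j$, and consider the normal subgroup of those $([g_i,v_i])_i\in\tGamma$ with $g_i=1$ for all $i\neq j$. Its commutator subgroup lies in the $j$-th factor $\cG$, is normal in $\cG$, and maps onto $\SL_r$. Taking commutators with the elements $[I_r,v]$ shows that it contains all of them. Hence it equals $\cG^1$.

\emph{Step 3.}
By Step~2, $\dim\tGamma$ exceeds the dimension of the group of $\diag(\det\Psi_0,\dots,\det\Psi_{J-1})$ by $J(r^2-1+rn)$. Apply Theorem~\ref{T:period} to both groups. It shows that the entries of $\Pi^{(j)}$ and $\Pi(y_i)^{(j)}$, for $j<J$, generate a field of transcendence degree $J(r^2-1+rn)$ over $\cQ(\det\Pi^{(j)}\mid j<J)$. Any one entry of $\Pi$ is a rational function of the others and of $\det\Pi$, because its cofactor is nonzero by Theorem~\ref{T:drinfeld}. So the remaining entries and their twists are algebraically independent over this field. Since $J$ is arbitrary, we are done.
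\end{proof}

\section{Applications and examples} \label{S:applications}

\subsection{Carlitz logarithms} \label{SS:carlitz}
For the Carlitz module we have $\Lambda_C=\tpi A[\ut]$ and $K_C=K_s$, so Corollary~\ref{C:logs} reads as follows.

\begin{corollary}
If $y_1,\dots,y_n\in\KK$ are linearly independent over $A[\ut]$ and each $\exp_C(y_i)$ is algebraic over $K_s$, then $y_1,\dots,y_n$ are algebraically independent over $K_s$.
\end{corollary}

\begin{remark}
Pellarin states his conjecture in a field of Hahn series that is an immediate extension of $\KK$. The corollary holds there too, for the following reasons. The complete field $\KK$ is stable \cite[\S\S3.6.2, 5.3.2]{BGR}, so it is algebraically closed in any immediate extension. Hence $\exp_C(y_i)\in\KK$. Next, $\exp_C(\KK)=\KK$, since the image is an open subgroup containing the dense subspace $\CC_\infty\otimes_{\FF_q}\FF_q(\ut)$. Finally, the kernel of $\exp_C$ on the larger field lies in $\KK$ by \cite[\S3.2]{Pel17}. Therefore $y_i\in\KK$.
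\end{remark}

\subsection{Pellarin $L$-values}
Recall from \cite{AT90} that
\[
  \omega(t)=(-\theta)^{1/(q-1)}\prod_{i\geqslant0}\bigl(1-t/\theta^{q^i}\bigr)^{-1},\qquad\omega^{(1)}=(t-\theta)\,\omega.
\]
The function $\Omega=1/\omega^{(1)}(z)$ is entire, with zeros at $\theta^{q^j}$ for $j\geqslant1$. It satisfies $\Omega^{(-1)}=(z-\theta)\Omega$ and $\Omega(\theta)=-1/\tpi$. For a pair $(n,\bm)$ put $\chi=\omega^\bm\Omega^n$, so that
\begin{equation} \label{E:chi}
  \chi^{(-1)}\in\oK(\ut)^\times\cdot(z-\theta)^n\chi.
\end{equation}
We first express $\zeta(n;\bm)$ as a period. The underlying formula for power sums is due to Anderson and Thakur~\cite{AT90} for $\bm=0$. In several variables it comes from \cite{APT18} and Demeslay~\cite{Demeslay}, and we include the derivation.

\begin{lemma} \label{L:zetaperiod}
There are $R\in\oK(\ut)[z]$ and an entire $\cL\in\KK[[z]]$ such that $\cL=R\chi+\cL^{(1)}$ and $\cL(\theta)\in K_s^\times\cdot\chi(\theta)\zeta(n;\bm)$.
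\end{lemma}

\begin{proof}
For variables $x_1,\dots,x_N$ let $\omega_x=\prod\omega(x_i)$, and let $\ell_d=\prod_{i=1}^d(\theta-\theta^{q^i})=\Omega(\theta)/\Omega^{(d)}(\theta)$. The log-algebraicity theorem in several variables \cite[\S\S1, 4, 5]{APT18} says that there are $c_0,\dots,c_k\in A[x_1,\dots,x_N]$ such that, for all $d\geqslant0$,
\[
  \sum_{\substack{a\text{ monic}\\ \deg_\theta a=d}}\frac{a(x_1)\cdots a(x_N)}{a}=\sum_{j=0}^{\min(d,k)}\frac{(\omega_xc_j)^{(d-j)}}{\ell_{d-j}\,\omega_x}.
\]
Choose $l$ with $q^l>n$, and take $N=|\bm|+q^l-n$. Apply $\tau^l$, set $m_i$ of the variables equal to $t_i$ for each $i$, and set the other $q^l-n$ equal to $z$. At $z=\theta$ the left side becomes the part $S_d$ of $\zeta(n;\bm)$ coming from the $a$ of degree $d$. We obtain
\[
  W(\theta)S_d=\sum_{j=0}^{\min(d,k)}\bigl(Wc_j^{(l)}\bigr)^{(d-j)}(\theta),\qquad W:=\bigl(\omega^\bm\omega(z)^{q^l-n}\bigr)^{(l)}\Omega^{q^l}.
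\]
Here $W/\chi$ lies in $A[\ut,z]$ and does not vanish at $z=\theta$. By \eqref{E:chi}, the terms with $d<j\leqslant k$ vanish at $\theta$ and may be added to the sum, and $\sum_{j\leqslant k}(Wc_j^{(l)})^{(-j)}=R\chi$ with $R\in\oK(\ut)[z]$. Thus $(R\chi)^{(d)}(\theta)=W(\theta)S_d$ for all $d\geqslant0$.

Write $R\chi=\sum a_iz^i$. For large $d$, the sum $\sum a_i^{(d)}\theta^i$ has a unique term of largest norm, given by the last $i$ with $\|a_i\|=\|R\chi\|$. So $\|W(\theta)S_d\|\geqslant\|R\chi\|^{q^d}$. As $S_d\to0$, we get $\|R\chi\|<1$. The same strict inequality holds on a disc of radius slightly larger than $1$. Hence $\cL:=\sum_{d\geqslant0}(R\chi)^{(d)}$ converges on every disc, and it has the required properties.
\end{proof}

\begin{theorem} \label{T:zeta}
The elements $\tpi,\omega(t_1),\dots,\omega(t_s)$, together with all $\zeta(n;\bm)$ such that $n\not\equiv|\bm|\pmod{q-1}$ and $(n,\bm)\notin p\ZZ^{s+1}$, are algebraically independent over $K_s$.
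\end{theorem}

\begin{proof}
Take distinct pairs $(n_i,\bm_i)$, $1\leqslant i\leqslant k$, as in the statement, with associated functions $\chi_i$ and $\cL_i$. Put
\begin{align*}
  \Psi&=\diag\bigl(\chi_1,\dots,\chi_k,\Omega,\omega(t_1),\dots,\omega(t_s)\bigr),\\
  G&=(\cL_1,\dots,\cL_k,0,\dots,0).
\end{align*}
By \eqref{E:chi} and Lemma~\ref{L:zetaperiod}, $\Psi$ and $[\Psi,G]$ are trivializations of admissible matrices. The functions $\Omega,\omega(t_1),\dots,\omega(t_s)$ are transcendental functions of distinct variables, so they are algebraically independent over $\cQ(z)$. Thus $\Gamma_\Psi\cong\GG_m^{s+1}$, acting on the $i$-th coordinate through the character $(n_i,\bm_i)$ for $i\leqslant k$. The diagonal cocharacter has positive weights, so Lemma~\ref{L:extension} provides $C$ and $U$. By Theorem~\ref{T:period}, it is enough to show that the projection of $U$ to the first $k$ coordinates is all of $\GG_a^k$.

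If it is not, then over $\oF$ it is annihilated by a nonzero additive polynomial in $X_1,\dots,X_k$. The space of such polynomials is stable under the torus. The monomials $X_i^{p^a}$ have pairwise distinct characters, because no $(n_i,\bm_i)$ is divisible by $p$. So one of these monomials, and hence some $X_i$, vanishes on $U$. By invariance,
\[
  \cL_i+c=f\chi_i\qquad\text{with }c\in F,\ f\in\cQ(z).
\]
Evaluate this at $z=\theta^{q^j}$ for large $j$. The right side vanishes. Since $\chi_i^{(d)}(\theta^{q^j})=0$ for $d<j$, we have $\cL_i(\theta^{q^j})=\cL_i(\theta)^{(j)}$. Also $c(\theta^{q^j})=c(\theta)^{(j)}$. Therefore $\cL_i(\theta)=-c(\theta)\in K_s$, and so $\chi_i(\theta)\zeta(n_i;\bm_i)\in K_s$. But $\|\zeta(n_i;\bm_i)\|=1$, and
\[
  \|\chi_i(\theta)\|=q^{(|\bm_i|-qn_i)/(q-1)}\notin q^{\ZZ}=\|K_s^\times\|.
\]
This contradiction completes the proof.
\end{proof}

\subsection{A non-isotrivial example} \label{SS:example}
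Let $s=1$, $t=t_1$, $r\geqslant2$, and
\[
  \phi_\theta=\theta+t\tau+\tau^r.
\]
Gezmi\c{s} and Papanikolas \cite[\S8.3]{GP19} showed that $\Lambda_\phi$ is free of rank $r$, so \eqref{E:hyp} holds.

\begin{proposition}
For this module $K_\phi=K(t)$. Consequently the $r^2$ entries of $\Pi$ are algebraically independent over $K(t)$, and any $r^2-1$ of them are transformally independent over $K(t)$.
\end{proposition}

\begin{proof}
By Theorems~\ref{T:drinfeld} and~\ref{T:difference}, only the first assertion needs proof. Here $\Phi$ is polynomial in $t$ and $z$. The proof of Lemma~\ref{L:entire}, with $\psi^*$ chosen over $\oK[t,z]$, shows that $\Psi$ is entire in both variables. Hence the $\lambda_i$ are meromorphic in $t$ on all of $\CC_\infty$. Elements of $K_\phi$ are therefore meromorphic and algebraic, and as in Lemma~\ref{L:regular} we get $K_\phi\subseteq\oK(t)$.

For $a\in\{0,1\}$, let $H_a\subseteq\CC_\infty$ be the endomorphism field of the ordinary Drinfeld $A$-module $\theta+a\tau+\tau^r$. The values $\lambda_i(a)$ are periods of this module. They are linearly independent over $K$, because $\Lambda_\phi\cap(t-a)\TT_1=(t-a)\Lambda_\phi$. Let $c\in K_\phi$ be regular at $a$, and write $c\bl=b\bl$ with $b\in\Mat_r(K(t))$. Then $b$ is regular at $a$, since a leading polar coefficient would annihilate $\bl(a)$. So $c(a)\in H_a$.

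We have $H_0=\FF_{q^r}(\theta)$. Thus the residue field of $K_\phi$ at $t=0$ is $\FF_{q^d}(\theta)$ for some $d$, and by Hensel's lemma the closure of $K_\phi$ in $\oK((t))$ is $\FF_{q^d}(\theta)((t))$. It follows that $K_\phi\subseteq\FF_{q^d}(\theta,t)$, so $K_\phi=\FF_{q^e}(\theta,t)$ for some $e$. Hence $\FF_{q^e}\subseteq H_1$.

Finally, $\theta+\tau+\tau^r$ has good reduction $\tau+\tau^r$ modulo $\theta$, and reduction is injective on endomorphisms. The commutant of $\tau+\tau^r$ in $\overline{\FF}_q[[\tau]]$ is $\FF_q[[\tau+\tau^r]]$. So $H_1$ embeds in $\FF_q((\theta))$, and $e=1$.
\end{proof}

\end{document}
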